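\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remarks}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\e{\varepsilon}
\def\PP{{\mathcal P}}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Homogenization of oscillatory Neumann data on a free boundary,\\ for general domains in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study fully nonlinear elliptic equations with a Neumann condition on a free boundary, when both the operator and the Neumann data oscillate periodically. This is the one-phase Bernoulli problem in a periodic medium, and its least solution models an advancing contact line. We prove that the least solutions and their free boundaries converge as the period tends to zero. The result holds in every dimension, with no convexity of the data and no symmetry of the homogenized operator. It covers all but countably many boundary heights, and every height when the data are star-shaped. The main ingredient is a homogenization theorem, with an algebraic rate, for arbitrary finite systems of monotone growth rules on the lattice (Theorem~\ref{thm:lattice}). It lets us compare solutions at two different scales directly, without a uniqueness theory for the limit problem.
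\end{abstract}

\section{Introduction}

Let $K\subset\R^n$, $n\ge2$, be the closure of a nonempty bounded open set with $C^2$ boundary. Let $t>0$, and let $g$ be a positive, continuous, $\Z^n$-periodic function. This paper concerns the limit $\e\to0$ in the problem
$$
\left\{\begin{array}{ll}
F(D^2u^\e,\frac x\e)=0&\hbox{ in }\{u^\e>0\}\setminus K,\\[4pt]
u^\e=t&\hbox{ on }K,\\[4pt]
|Du^\e|=g(\frac x\e)&\hbox{ on }\partial\{u^\e>0\}.
\end{array}\right.\leqno(P_\e)
$$
The operator $F$ is periodic, uniformly elliptic and positively homogeneous (see Section 2), and $\bar F$ denotes its homogenization. The main difficulty is already present for the Laplacian.

The last line of $(P_\e)$ is an oscillatory Neumann condition. Choi and Kim \cite{CK} homogenized such a condition on the boundary of a given domain, assuming that this boundary has no flat part and that $\bar F$ is rotation invariant. In $(P_\e)$ the domain is unknown, so flat parts cannot be excluded by assumption, and they do occur. The medium can also pin the free boundary in many different positions, so that $(P_\e)$ has many solutions. This is the mechanism of contact angle hysteresis.

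The state reached by an advancing drop is Perron's least solution
$$
u^\e_{t,K}:=\inf\{v:\ v\hbox{ is an $\e$-supersolution in }\R^n,\ v\ge t\hbox{ on }K\}
$$
(see Definition~\ref{def:super}). We also allow an initially wet region. A {\it datum} is a triple $\Theta=(t,K,\Omega)$, where $\Omega\supset K$ is a bounded open set each of whose components meets $K$. We define $u^\e_\Theta$ by the same infimum with the extra requirement that $v>0$ in $\Omega$. We write
$$
\Theta'\prec\Theta\quad\hbox{ if }\quad t'<t,\quad K'\subset K,\quad\overline{\Omega'}\subset\Omega .
$$

The homogenized slope comes from a cell problem. For a unit vector $\nu$ let
$$
\bar\mu(\nu):=\sup\{\alpha:\ \hbox{some $1$-supersolution $v$ in $\R^n$ has }\sup_y|v(y)-\alpha(-y\cdot\nu)_+|<\infty\}.
$$
We call $\nu$ {\it totally irrational} if $\nu\cdot z\ne0$ for all $z\in\Z^n\setminus\{0\}$. We say that a family $u^\e$ {\it homogenizes} if, as $\e\to0$, the whole family converges uniformly to a function $u$, and $\partial\{u^\e>0\}\to\partial\{u>0\}$ in the Hausdorff distance.

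\begin{theorem}\label{main}
Let $n\ge2$ and let $F$ satisfy (F1)--(F4).
\begin{itemize}
\item[(a)] For every $K$, the family $u^\e_{t,K}$ homogenizes for all but countably many $t>0$. If $K$ is star-shaped, it homogenizes for every $t>0$.
\item[(b)] Let $\Theta_s$ be data indexed by an interval, with $\Theta_{s'}\prec\Theta_s$ for $s'<s$. Then $u^\e_{\Theta_s}$ homogenizes for all but countably many $s$. Moreover $u^\e_\Theta$ homogenizes whenever $(\beta t,\beta K,\beta\Omega)\prec\Theta$ for all $0<\beta<1$.
\item[(c)] {\rm[Theorem~\ref{thm:limit}]} Each of these limits solves $\bar F(D^2u)=0$ in $\{u>0\}\setminus K$. On the free boundary, with outer normal $\nu$, it satisfies $|Du|\le\bar\mu(\nu)$ in the viscosity sense. Equality holds where $\nu$ is totally irrational (outside $\overline\Omega$ in case (b)).
\end{itemize}
\end{theorem}

\begin{remark}\rm
1. Parts (a) and (b) follow from a comparison between different scales which has no exceptional set: $\limsup u^\e_{\Theta'}\le\liminf u^\e_\Theta$ whenever $\Theta'\prec\Theta$ (Theorem~\ref{thm:comp}). Thus the exceptional parameters are among those where the limit jumps. Jumps occur even for constant $g$, when two parts of the wet set merge; see \cite{FKP}.

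2. We do not claim that the conditions in (c) determine $u$. We also do not treat receding solutions, and we obtain no rate for $(P_\e)$.
\end{remark}

\medskip
$\circ$ {\it Discussion of earlier results}
\medskip

On a given domain, the analysis of \cite{CK} rests on the continuity of the homogenized data as a function of the normal. For Dirichlet data, Feldman \cite{F1} removed the rotation invariance by showing that the points with rational normal can be neglected when they form a small set. Feldman and Kim \cite{FK} then showed that discontinuities at those points are generic.

For the free boundary problem the rational directions cannot be neglected. Caffarelli and Lee \cite{CL} introduced $(P_\e)$ for the Laplacian and found facets in convex limit shapes. Hysteresis was studied for capillary drops by Caffarelli and Mellet \cite{CM}, and for a dynamic model by Kim \cite{Kim}. Feldman \cite{F2} analyzed plane-like solutions and the discontinuities of the pinning interval. He obtained strong results on limit shapes for $n=2$ and preliminary ones for $n\ge3$. For one explicitly solvable lattice model, Feldman and Smart \cite{FS} proved convergence for convex data in all dimensions, and for strongly star-shaped data in the plane. See \cite{FP} for comparison with convex data, \cite{FKP} for the evolution built from extremal solutions, and \cite{FH} for a related pinned Neumann problem.

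The convergence proofs in these works go through a comparison principle for a limit problem with a discontinuous boundary condition. For non-convex data in dimension $n\ge3$ we know of no such principle for the limit of $(P_\e)$, and of no earlier convergence theorem, even for the Laplacian.

\bigskip
$\circ$ {\it Main ingredients and difficulties}
\medskip

On a facet the microscopic free boundary consists of terraces separated by steps. When $n\ge3$ the steps are themselves pinned interfaces, and whether a new layer forms may depend on the shape of the whole facet. We make no attempt to describe this. Instead we show that anything which stops the free boundary at one small scale can be rebuilt at every other small scale.

First we replace the PDE, at the cost of a small error in the slope, by finitely many monotone rules on $\Z^n$. The long-range part of the problem enters only through the macroscopic slope. After an inf-convolution, this slope has matching upper and lower bounds down to the scale $\e$.

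Second, and this is the main step, we prove that {\it every} finite system of monotone rules behaves in the same way at all small scales. The proof doubles the variables and proceeds by induction over rational subspaces. It has to be quantitative, since the errors are summed over dyadic scales.

The separation of scales near a rational direction goes back, in this subject, to \cite{CK}. Our induction also borrows from the classification of resonances in \cite{N}, the flattened test functions of \cite{GP}, and the nested half-spaces used for energy games in \cite{JLS}. Rules with one state per site are those of general bootstrap percolation \cite{BSU}. Inf-convolutions and tangent balls are Caffarelli's tools; see \cite{CS}.

\bigskip
$\circ$ {\it Outline of the paper}
\medskip

Section 2 collects the estimates on supersolutions. Section 3, which uses no PDE, proves the theorem on the lattice. Section 4 translates between supersolutions and lattice configurations. Parts (a) and (b) of Theorem~\ref{main} are proved in Section 5, and part (c) in Section 6.

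\section{Preliminaries}

\subsection{The operator and its homogenization}

Let $\PP^\pm$ be the Pucci operators with some fixed ellipticity constants. As in \cite{CK}, we assume:
\begin{itemize}
\item[(F1)] $F(sM,y)=sF(M,y)$ for $s>0$;
\item[(F2)] $|F(M,x)-F(M,y)|\le C|x-y|\,\|M\|$;
\item[(F3)] $-\PP^+(M-M')\le F(M,y)-F(M',y)\le-\PP^-(M-M')$;
\item[(F4)] $F(M,\cdot)$ is $\Z^n$-periodic.
\end{itemize}
A constant is {\it universal} if it depends only on $n$, $F$ and $g$. Differential inequalities are meant in the viscosity sense.

We use the comparison principle and Perron's method for the Dirichlet problem \cite{IL,CIL}. From \cite{CC} we use the Harnack inequality and the H\"older estimate, which are uniform in $\e$, and the interior $C^{1,\alpha}$ estimate, for $\bar F$ and for $F(\cdot,y)$ on balls of radius at most $1$. A {\it radial barrier} is a function built from $|x|^{-b}$, which satisfies $\PP^-(D^2|x|^{-b})>0$ for large $b$.

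\begin{theorem}[\cite{E}]\label{thm:evans}
There is an operator $\bar F(M)$ satisfying (F1) and (F3) with the following property. Any locally uniform limit, as $\e\to0$, of subsolutions (supersolutions) of $F(D^2v,\frac x\e)=0$ is a subsolution (supersolution) of $\bar F(D^2v)=0$.
\end{theorem}

\subsection{Supersolutions and regularity results}

\begin{definition}\label{def:super}
A continuous function $v\ge0$ on an open set $U$ is an {\rm$\e$-supersolution} if
\begin{itemize}
\item[(i)] $F(D^2v,\frac x\e)\ge0$ in $\{v>0\}$;
\item[(ii)] $|D\varphi(x)|\le g(\frac x\e)$ whenever a smooth $\varphi$ touches $v$ from below at a zero $x$ of $v$.
\end{itemize}
It is {\rm reduced} if equality holds in (i).
\end{definition}

This class is closed under minima and under translations by $\e\Z^n$. In (ii) it suffices to test with strict subsolutions, since $\varphi$ can be replaced by $(1-\sigma)\varphi+C\varphi^2$. Hence the class is also stable under locally uniform limits, with $F$ and $g$ allowed to converge as well.

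The next proof uses the blow-up argument of Alt and Caffarelli \cite{AC}.

\begin{lemma}\label{lem:grad}
Let $v$ be a reduced $\e$-supersolution in $U$. Let $v(x)>0$ and $d=\dist(x,\{v=0\})$.
\begin{itemize}
\item[(a)] If $\bar B_d(x)\subset U$, then $v(x)\le Cd$ with $C$ universal.
\item[(b)] Let $\e=1$ and $B_2(x)\subset U$. Then $|Dv(x)|\le C_0(1+v(x))$ with $C_0$ universal. For each $\delta>0$ there is $\kappa\in(0,1)$, independent of $v$ and $x$, such that $|Dv(x)|\le(1+\delta)g(x)$ if $v(x)<\kappa$.
\end{itemize}
\end{lemma}

\begin{proof}
By Harnack's inequality $v\ge cv(x)$ in $B_{d/2}(x)$. So a radial barrier of slope $cv(x)/d$ touches $v$ from below at the nearest zero, which gives (a). For $\e=1$ the interior estimate gives $|Dv(x)|\le Cv(x)/\min(d,1)$. This proves the first claim of (b), and reduces the second to the case of small $d$.

Consider sequences $v_k,x_k$ with $d_k\to0$, where $v_k$ is a reduced $1$-supersolution in $B_{R_kd_k}(x_k)$ and $R_k\to\infty$. Let $\Gamma<\infty$ be the largest possible limit of $|Dv_k(x_k)|/g(x_k)$, and take a sequence attaining it. We must show that $\Gamma\le1$.

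Along a subsequence $x_k\to x_*$ modulo $\Z^n$, and $v_k(x_k+d_k\,\cdot)/d_k\to w$ locally uniformly and in $C^1_{loc}(B_1)$. The limit is a supersolution for the coefficients frozen at $x_*$. It solves the frozen equation in $B_1$ and has a zero on $\partial B_1$. By the definition of $\Gamma$ we have $|Dw|\le\Gamma g(x_*)$ in $B_1$, with equality at $0$. Directional derivatives of $w$ obey the strong maximum principle, so $w$ is affine in $B_1$. Then $\Gamma g(x_*)(1-|x|^2)/2$ touches $w$ from below at its zero, and $\Gamma\le1$.
\end{proof}

\begin{lemma}\label{lem:least}
Let $\Theta=(t,K,\Omega)$ be a datum and $u^\e=u^\e_\Theta$.
\begin{itemize}
\item[(a)] $u^\e$ is an $\e$-supersolution in $\R^n$, reduced in $\R^n\setminus K$, positive in $\Omega$, and equal to its maximum $t$ on $K$. The $u^\e$ are equicontinuous and supported in a fixed ball.
\item[(b)] Suppose $u^\e\to u$ uniformly along a sequence $\e\to0$. Then $u$ is positive in $\Omega$, is locally Lipschitz off $K$, and solves $\bar F(D^2u)=0$ in $\{u>0\}\setminus K$. The zero sets, the positivity sets and the free boundaries converge in the Hausdorff distance.
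\item[(c)] $u^\e_{t,K}=u^\e_\Theta$ for all $\e$ if $\Omega=K+B_\rho$ and $\rho\le\rho_0(t,K)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) For large $R$, the function $v_0=\min\{t,\,t(4R^2-|x|^2)_+/(3R^2)\}$ is a competitor for every $\e$. Given any competitor, let $v$ be its minimum with $v_0$. Replace $v$ in $\{v>0\}\setminus K$ by the solution with the same boundary values; at its zeros $v$ itself serves as a barrier. The result lies below $v$. By the strong maximum principle it is positive in $\Omega$, and it vanishes identically near any new zero. So it is a competitor which is reduced off $K$.

Such competitors are equicontinuous, uniformly in $\e$, by Lemma~\ref{lem:grad}(a), the H\"older estimate, and radial barriers at $\partial K$. Any two of them lie above a third. Hence $u^\e$ is a uniform limit of them, and (a) follows.

(b) The first claims follow from Theorem~\ref{thm:evans}, the strong maximum principle, Lemma~\ref{lem:grad}(a) and the interior gradient estimate for $\bar F$.

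Suppose $u=0$ on $\bar B_\rho(x)$, so that this ball misses $\Omega$. Take a radial barrier which vanishes exactly on $\bar B_{\rho/2}(x)$ and has slope less than $\min g$. For small $\e$ it exceeds $u^\e$ on $\partial B_\rho(x)$, and minimality gives $u^\e=0$ on $B_{\rho/2}(x)$. Now suppose $u^\e>0$ on a fixed ball along a subsequence. By Harnack's inequality $u$ is positive or identically zero there, and we have just excluded the second case. These two facts and the uniform convergence give the Hausdorff convergence.

(c) $K$ is a union of closed balls of some radius $r$. Let $\bar B_r(x)$ be one of them, and let $v$ be an $\e$-supersolution with $v\ge t$ on $K$. If the zero of $v$ nearest to $x$ is at distance $r+\rho\le2r$, then a radial barrier of slope $ct/\rho$ touches $v$ from below there. So $\rho\ge ct/\max g$.
\end{proof}

\subsection{Localization at a tangent ball}

For a ball $B$ and $y\in\partial B$, let $\nu_y$ be the outer normal. The first lemma is Caffarelli's lemma on linear behavior \cite{CS}, in the form we need.

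\begin{lemma}\label{lem:linear}
Let $u>0$ satisfy $\PP^-(D^2u)\le0$ in $B$. Suppose $u$ is defined and Lipschitz near $y\in\partial B$, and $u(y)=0$. Then there is $\beta>0$ such that $u(y+h)=-\beta\,h\cdot\nu_y+o(|h|)$ for $h\cdot\nu_y\le0$.
\end{lemma}

\begin{proof}
Let $\varphi$ be the radial subsolution which is positive in $B$, with $\varphi=0$ and $|D\varphi|=1$ on $\partial B$. As $\rho\to0$, the number $\beta(\rho)=\inf_{B\cap B_\rho(y)}u/\varphi$ increases to some $\beta\in(0,\infty)$. This gives the lower bound.

Suppose the upper bound fails along $h_k\to0$, and let $\rho=4|h_k|$. The function $w=u-\beta(\rho)\varphi$ is nonnegative and satisfies $\PP^-(D^2w)\le0$ in $B\cap B_\rho(y)$. Since $u$ is Lipschitz, $w\ge c\rho$ on a ball of radius $c\rho$ in $B\cap B_{\rho/2}(y)$. Radial barriers then give $w\ge c'\varphi$ in $B\cap B_{\rho/2}(y)$, with $c'>0$ independent of $k$. Thus $\beta(\rho/2)\ge\beta(\rho)+c'$, which is impossible.
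\end{proof}

The second lemma carries a macroscopic slope down to arbitrarily small distances.

\begin{lemma}\label{lem:slope}
Let $B=B_r(x_0)$, let $v$ be continuous in a neighborhood $U$ of $\bar B$, and let $\beta,\delta>0$. There is $\rho>0$ such that the following holds for all $f\in C(U)$ and all balls $B'$ whose center and radius are within $\rho$ of those of $B$.
\begin{itemize}
\item[(a)] Suppose $v(y+h)\ge-\beta\,h\cdot\nu_y-o(|h|)$ at each $y\in\partial B$. If $f\ge(v-\rho)_+$ and $\PP^-(D^2f)\le0$ in $B'$, then
$$f\ge(1-\delta)\beta\min\{\dist(\cdot,\partial B'),\rho\}\quad\hbox{ in }B'.$$
\item[(b)] Suppose $v(y+h)\le\beta(h\cdot\nu_y)_++o(|h|)$ at each $y\in\partial B$. If $f\le v+\rho$ and $\PP^+(D^2f)\ge0$ in $U$, and $f=0$ in $B'$, then
$$f\le(1+\delta)\beta\dist(\cdot,B')\quad\hbox{ where }\dist(\cdot,B')\le\rho .$$
\end{itemize}
\end{lemma}

\begin{proof}
In (a) the minimum principle lets us restrict to points within $\rho$ of $\partial B'$. Suppose that a claim fails for $\rho_k\to0$, $f_k$ and $B_k$, at points $x_k$. Let $y_k\in\partial B_k$ be nearest to $x_k$, and assume $y_k\to y\in\partial B$. Let $d_k$ be the distance to $\partial B_k$. Put $w_k=\beta d_k-f_k$ inside $B_k$ in case (a), and $w_k=f_k-\beta d_k$ outside $B_k$ in case (b).

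Then $w_k\le0$ on $\partial B_k$, and $\PP^+(D^2w_k)\ge-C$ near $y$. Given $\sigma>0$, the hypothesis at $y$ gives $w_k\le\sigma s$ in $B_s(y_k)$, for small $s$ and then large $k$. The domain of $w_k$ has an exterior tangent ball of radius $s$ at $y_k$. A radial barrier therefore gives $w_k(x_k)\le C(\sigma+s)|x_k-y_k|$. For small $\sigma$ and $s$ this contradicts $w_k(x_k)>\delta\beta|x_k-y_k|$.
\end{proof}

\section{Homogenization on the lattice}

Let $S$ be a finite set of {\it states}. An {\it atom} is an element $(z,s)$ of $\Z^n\times S$, and $z$ is its {\it site}. A {\it rule} consists of a finite, possibly empty, set $\Sigma$ of atoms and a state $s$. A set $W$ of atoms {\it obeys the rule at $z$} if
$$
z+\Sigma\subset W\ \Longrightarrow\ (z,s)\in W .
$$
Fix finitely many rules, and for each of them a bounded set $G\subset\R^n$, its {\it region}. Let $W_\e(\eta)$ be the smallest set of atoms which obeys each rule at all sites with $\dist(\e z,G)\le\eta$. This set is finite. It is obtained from the empty set by applying the rules in successive rounds.

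\begin{theorem}\label{thm:lattice}
There is $\gamma=\gamma(n)>0$, and there are $C,\e_0>0$ depending on the rules and their regions, with the following property. If $\e,\e'\le\e_0$, $0\le\eta\le1$ and $|\e x-\e'y|\le1$, then
$$
(y,s)\in W_{\e'}(\eta)\ \Longrightarrow\ (x,s)\in W_\e\big(\eta+|\e x-\e'y|+C\max(\e,\e')^\gamma\big).
$$
\end{theorem}

\subsection{Doubling of variables and a sketch of the proof}

A {\it system} consists of a finite set $S$, finite sets $X,Y\subset\Z^n\times S$, an integer-valued {\it rank} on $Y$, a step bound $\varrho\ge1$ and a ratio $\lambda\in[\frac12,2]$. A {\it pair} is a triple $(x,y,s)$ with $(x,s)\in X$ and $(y,s)\in Y$. Its rank is that of $(y,s)$, and its {\it discrepancy} is
$$
\xi=x-\lambda y .
$$
A {\it successor} of $(x,y,s)$ is a pair $(x+e,y+e,s')$ of smaller rank with $|e|\le\varrho$.

\begin{proposition}\label{prop:pairs}
There is $k_0=k_0(n)\ge1$ with the following property. Let $m\ge k_0$ and $m^{k_0}\le N\le e^m$. Consider a system with $\#S\le m$, $\varrho\le m$ and all sites in $B_N$. If some pair has discrepancy $\xi_0$, then some pair with $|\xi-\xi_0|\le N/m$ has no successor.
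\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}, given Proposition~\ref{prop:pairs}]
First let $\lambda=\e'/\e\in[\frac12,2]$, and allow $\eta\le2$ and $\sigma:=|\e x-\e'y|\le2$. Put $\gamma=1/k_0$, $N=C'/\e$ with $C'$ large, and $m=N^\gamma$. Let $Y=W_{\e'}(\eta)$, ranked by the round in which an atom is added. Let $X$ consist of the atoms with site in $B_N$ which are not in $W:=W_\e(\eta+\sigma+\e N/m)$. Let $\varrho$ bound the range of the rules.

Suppose that $(x,y,s)$ is a pair, with discrepancy $\xi_0$. Any pair $(x_1,y_1,s_1)$ with $|\xi-\xi_0|\le N/m$ satisfies $|\e x_1-\e'y_1|\le\sigma+\e N/m$. Hence $W$ obeys at $x_1$ the rule $(\Sigma,s_1)$ which added $(y_1,s_1)$ to $Y$. So $(x_1+e,s')\notin W$ for some $(e,s')\in\Sigma$, and $(x_1+e,y_1+e,s')$ is a successor. For small $\e$ this contradicts Proposition~\ref{prop:pairs}. Since $\e N/m\le C\e^\gamma$, the theorem follows in this case.

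In general, join $\e'$ to $\e$ by a chain of dyadic scales, and at each intermediate scale take the lattice point nearest to $\e'y$. The errors form a geometric series.
\end{proof}

$\circ$ {\it Idea of the proof of Proposition~\ref{prop:pairs}.} If $\lambda=1$ we simply follow successors until we stop. If $\lambda\ne1$ the discrepancy drifts as we do so. What we can use against the drift is that any $x$ and $y$ with the same state form a pair.

We touch the set of discrepancies by a test function with gradient $p$, and arrange that it is flat along the rational subspace $L$ orthogonal to $p$. At a contact, $x$ must then be nearly the lowest point of its state in a long window parallel to $L$. There are few windows, so $p\cdot x$ takes few values. We can therefore change the test function near these values so that passing to a successor hardly affects it.

Now minimize again. Either a gradient appears along $L$, and $L$ gets smaller, or the near-minimizers occupy only a few parallel layers. In the second case we count the layer as part of the state, and the dimension drops. The next three subsections carry this out.

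\subsection{Orders of magnitude}

Suppose that Proposition~\ref{prop:pairs} is false. Then for each $j$ there is a counterexample with $m_j\ge j$ and $m_j^j\le N_j\le e^{m_j}$. Fix a nonprincipal ultrafilter on the indices $j$. {\it In the rest of Section 3 every object is a sequence indexed by $j$, and a relation is said to hold if it holds for a set of $j$ in the ultrafilter.} We omit $j$. The letter $k$ denotes an integer independent of $j$.

For $a,b\ge0$ we write
$$
a\lesssim b\ \hbox{ if }a\le m^kb\hbox{ for some }k,\qquad
a\ll b\ \hbox{ if }m^ka\le b\hbox{ for every }k,
$$
and $a\approx b$ if $a\lesssim b\lesssim a$. Thus $N\gg1$ and $\log N\lesssim1$. We always have $a\ll b$ or $b\lesssim a$. If $0<a\ll b$, then $a\ll\sqrt{ab}\ll b$. A bound of either kind which holds for every choice of elements from a sequence of sets holds uniformly on these sets, as one sees by choosing nearly worst elements.

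A vector $c\in\Z^n$ is {\it short} if $|c|\lesssim1$. A subspace $L$ is {\it short} if it has a basis of short vectors $c_i$. Let $\pi_L$ be the orthogonal projection onto $L$. The Gram determinant of the $c_i$ is a positive integer, so by Cramer's rule every $v\in L$ has coordinates $\lesssim|v|$. Hence
\begin{equation}\label{short}
|\pi_Lp|\lesssim\max_i|p\cdot c_i|\quad(p\in\R^n),\qquad\dist(v,L\cap\Z^n)\lesssim1\quad(v\in L).
\end{equation}

\begin{definition}
Let $L\subset V$ be short subspaces. A {\rm trap of type $(V,L)$} is a system with $\#S,\varrho\lesssim1$, whose sites lie in $V$ and have length $\lesssim N$, and which has a pair $(0,0,s_0)$, together with a radius $R\approx N$, vectors $p,q\in V\cap L^\perp$ and a seminorm $\|\cdot\|$ on $V$ vanishing on $L$, such that:
\begin{itemize}
\item[(T1)] $|p-q|\ll1$, and $\|c\|\ll1$ for every short $c\in V$.
\item[(T2)] For every short $c\in V\setminus L$, the numbers $p\cdot c$ and $q\cdot c$ have the same sign, and
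$$|p\cdot c|\approx|q\cdot c|\gg\|c\|+1/N.$$
\item[(T3)] Every pair in the {\rm zone} $\{\|x\|\le1,\ \|y\|\le1,\ |\pi_L\xi|\le R\}$ has a successor and satisfies
$$p\cdot x-q\cdot y\ge-1.$$
\end{itemize}
\end{definition}

Translating $X$ and $Y$ separately preserves successors. So our counterexamples form a trap of type $(\R^n,\R^n)$, with $p=q=0$ and $R=N/m$. On the other hand there is no trap with $V=\{0\}$, since a pair of least rank has no successor. We will reach a contradiction by lowering $\dim V+\dim L$.

\subsection{Choice of a nonresonant direction}

Let $f$ be a continuous function on a compact subset of a short subspace $L$. We say that $\nu\in L$ is a {\it slope} of $f$ at $w$ if, for some $\Lambda,\rho\approx1$,
\begin{equation}\label{slope}
f(w+h)\ge f(w)+\nu\cdot h-\Lambda|h|^2\quad\hbox{ for }|h|\le\rho .
\end{equation}
Here and below, inequalities are required only where their terms are defined. The next lemma finds a slope for which the lower bound is flat in all resonant directions.

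\begin{lemma}\label{lem:geom}
Let $\zeta$ be a function on a finite subset of $L$. Suppose it has a slope $\nu_1$ at $\eta_1$, with $|\nu_1|\approx1$ and radius $\rho_1$ in \eqref{slope}. Let $0<\delta_0\ll1$. Then there are a short subspace $L'\subsetneq L$, a point $\eta_2$, a vector $\nu\in L\cap L'^\perp$, and numbers $\delta_0\le\delta\ll1$ and $1\lesssim r\le\rho_1/4$, such that
\begin{itemize}
\item[(i)] $|\eta_2-\eta_1|\le\rho_1/2$ and $\zeta(\eta_2)\le\zeta(\eta_1)+1$;
\item[(ii)] $|\nu|\lesssim1$, and $|\nu\cdot c|\gtrsim1$ for every short $c\in L\setminus L'$;
\item[(iii)] $\zeta(\eta_2+h)\ge\zeta(\eta_2)+\nu\cdot h-2\delta$ if $|\pi_{L'}h|\le r$ and $|h-\pi_{L'}h|\le\delta^{2/3}$.
\end{itemize}
\end{lemma}

\begin{proof}
1. {\it Inf-convolution.} Suppose that \eqref{slope} holds with $|\nu|\lesssim1$, and let $1\lesssim r'\le\rho/10$. On the ball of radius $r'$ about $w+\nu/(4\Lambda)$ in $L$, define
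$$
\tilde f(a)=\min_{|w'-w|\le\rho}\big\{f(w')+2\Lambda|w'-a|^2\big\}.
$$
Let $w'=w+h$ be a minimizer. Comparing it with $w$ and using \eqref{slope} gives $\Lambda|h|^2\le4\Lambda r'|h|$. So $|w'-w|\le4r'$, and $f(w')\le f(w)+1$ if $r'$ is small. The vector $\nu'=4\Lambda(a-w')$ is a slope of $f$ at $w'$, and $|\nu'-\nu|\le20\Lambda r'$. The function $\tilde f$ is Lipschitz, and $D\tilde f(a)=\nu'$ wherever it is differentiable. Finally,
\begin{equation}\label{infconv}
f(w'+h)-f(w')\ge\tilde f(a+h)-\tilde f(a).
\end{equation}

2. {\it Choice of $L'$.} A {\it model} is a Lipschitz function $f$ on a closed ball $B\subset L$, of radius $\gtrsim1$ and at most $\rho_1$, with two properties.
\begin{itemize}
\item[(M1)] $|Df|\lesssim1$ and $\nu_1\cdot Df\gtrsim1$, uniformly almost everywhere.
\item[(M2)] There is $\delta_1\ll1$ such that for each $w\in B$ some $\eta_2$ satisfies (i) and
$$\zeta(\eta_2+h)-\zeta(\eta_2)\ge f(w+h)-f(w)-\delta_1.$$
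\end{itemize}
Step 1 applied to $\zeta$, with $r'$ small, gives a model. Among all models $f$ and short subspaces $L'\subset L$ with $Df\perp L'$, choose one with $\dim L'$ maximal. By (M1), $L'\ne L$. Slopes of $f$ at interior points are orthogonal to $L'$ and satisfy the bounds in (M1).

\medskip
3. {\it Removing resonances up to a given length.} Let $\nu$ be a slope of $f$ at a point $w$ with $\dist(w,\partial B)\gtrsim1$. Fix $k$ and $\sigma\approx1$. We claim that there is a slope $\nu'$ at a point $w'$, with $|w'-w|+|\nu'-\nu|\le\sigma$, such that
\begin{equation}\label{nonres}
|\nu'\cdot c|\gtrsim1\quad\hbox{ for all }c\in(L\cap\Z^n)\setminus L'\hbox{ with }|c|\le m^k.
\end{equation}

Let $E(\nu)$ be the span of $L'$ and of the vectors $c\in L\cap\Z^n$ with $|c|\le m^k$ and $|\nu\cdot c|\ll1$. It is a short subspace, and $|\pi_{E(\nu)}\nu|\ll1$ by \eqref{short}. If $E(\nu)=L'$ we are done, so suppose $E:=E(\nu)\ne L'$.

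We have $|\nu\cdot c|\gtrsim1$ uniformly over $c\in(L\cap\Z^n)\setminus E$ with $|c|\le m^k$. Apply Step 1 to $f$, with $\rho\le\dist(w,\partial B)$. If $r'\approx1$ is small enough, all the slopes $\nu'$ it produces satisfy $E(\nu')\subset E$ and $|w'-w|+|\nu'-\nu|\le\sigma/n$. By \eqref{infconv}, $\tilde f$ is a model.

If $E(\nu')=E$ for all these slopes, then $|\pi_ED\tilde f|\ll1$ uniformly. Let $a_0$ be the center of the domain of $\tilde f$. The function $a\mapsto\tilde f(a-\pi_E(a-a_0))$ then differs from $\tilde f$ by $\ll1$ and still satisfies (M1). So it is a model whose gradient is orthogonal to $E$, contrary to the choice of $L'$. Hence some $\nu'$ has $E(\nu')\subsetneq E$. At most $n$ repetitions prove the claim.

\medskip
4. {\it Diagonal choice.} Add to $f$ a large multiple of the squared distance to the center of $B$, and minimize. This gives a slope at a point of $\frac14B$. Starting there, apply Step 3 successively for $k=1,2,\dots$. Take the numbers $\sigma$ so small that the points stay in $\frac12B$, and that each lower bound \eqref{nonres}, once obtained, is at worst halved by all later stages together. Let $\Lambda_k,\rho_k$ be the constants in \eqref{slope} at stage $k$.

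Put $\delta=\max(\delta_0,\delta_1)$. For each index $j$ use the last stage $k\le j$ such that, at this index, the conclusions of all stages up to $k$ hold, $\Lambda_k\le\delta^{-1/3}$ and $\rho_k\ge\delta^{2/3}$. This stage tends to infinity along the ultrafilter. We obtain $w\in\frac12B$ and $\nu$ satisfying (ii), with
$$
f(w+h)\ge f(w)+\nu\cdot h-\delta\quad\hbox{ for }|h|\le\delta^{2/3}.
$$
Both sides are invariant along $L'$. So (M2) gives (i) and (iii), with $r$ a quarter of the radius of $B$.
\end{proof}

\subsection{Reduction of the dimension}

\begin{lemma}\label{lem:A}
If there is a trap of type $(V,V)$ with $V\ne\{0\}$, then there is one of type $(V,L')$ with $L'\subsetneq V$.
\end{lemma}

\begin{proof}
Among the pairs with $|\xi|\le R/4$ let $P$ have least rank. Delete from $Y$ all atoms whose rank is at least that of $P$. The remaining pairs with $|\xi|\le R$ still have successors. None of them has $|\xi|\le R/4$, but a successor of $P$ remains and has $|\xi|\le R/3$.

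Let $\zeta=0$ on the set of remaining values of $\xi/N$, and let $\eta_1$ be a point of this set nearest to $0$. Then $-2\eta_1$ is a slope at $\eta_1$, with $\Lambda=1$ and $\rho_1=R/(2N)$. Apply Lemma~\ref{lem:geom} with $\delta_0=N^{-1/2}$. Translate a pair with $\xi=N\eta_2$ to the origin, and set
$$
p'=-\frac{\nu}{2\delta N},\qquad q'=\lambda p',\qquad\|x\|'=\frac{3|x-\pi_{L'}x|}{\delta^{2/3}N},\qquad R'=rN .
$$
Then (T1) holds because $\delta N\gg1$, (T2) follows from (ii), and (T3) follows from (i) and (iii).
\end{proof}

\begin{lemma}\label{lem:B}
Suppose there is a trap of type $(V,L)$ with $L\ne V$. Then there is either a trap of type $(V,L')$ with $L'\subsetneq L$, or a trap of type $(V,L)$ with $|p|\gg1$.
\end{lemma}

\begin{proof}
1. {\it Parameters.} By (T2) and \eqref{short}, $|p|\approx|q|$. Put $\mu=1$ if $|p|\gtrsim1$, and $\mu=|q|/|p|$ if $|p|\ll1$. Then
$$
\sigma:=|\mu p-q|+\max_{v\in V,\,|v|=1}\|v\|+\frac1N\ \ll\ \min(1,|p|).
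$$
This is immediate from (T1) and (T2), except for the first term when $|p|\ll1$. In that case let $v=p/|p|-q/|q|$. If $|v|\gtrsim1$, then by \eqref{short} some short vector of $V$ near a large multiple of $v$ would have products of opposite signs with $p$ and $q$. So $|v|\ll1$, as needed.

Choose $\tau$ with $\sigma\ll\tau\ll\min(1,|p|)$. Define
$$
a(x)=p\cdot x+10\|x\|,\qquad b(y)=q\cdot y-10\|y\|,\qquad R_1=\frac{R}{10\log N}\approx N .
$$

2. {\it The test function.} Partition $L$ into cubes of diameter $R_1/2$, called windows (if $L=\{0\}$ there is one window). For a state $s$ and a window $Q$, call
$$
\min\{a(x):\ (x,s)\in X,\ \|x\|\le1,\ \pi_Lx\in Q\}
$$
a {\it floor}, provided the set is not empty. The number $M$ of floors is $\lesssim1$. Put $\ell=1/(4M(1+\mu))\approx1$.

Define $\theta$ by $\theta(0)=0$ and $\theta'=1+(\mu-1)\chi$. Here $\chi:\R\to[0,1]$ is $\ell^{-1}$-Lipschitz, equals $1$ within $\ell$ of the set of floors, and vanishes at distance more than $2\ell$ from it. Then
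$$
|\theta(t)-t|\le1,\qquad\theta'\approx1,\qquad|\theta''|\lesssim1,\qquad\theta'=\mu\ \hbox{ within $\ell$ of each floor}.
$$
Let $\Phi=\theta(a(x))-b(y)$. It vanishes at $(0,0,s_0)$, and by (T3) every pair in the zone satisfies
\begin{equation}\label{coercive}
\Phi\ge-2+10(\|x\|+\|y\|).
\end{equation}
Let $P_1$, with discrepancy $\xi_1$, minimize $\Phi+\tau\exp(|\pi_L\xi|/R_1)$ among the pairs in the zone. Put $\beta=\tau\exp(|\pi_L\xi_1|/R_1)$. The minimum is at most $\tau$, and $\tau\ge1/N$. Hence
$$
\Phi(P_1)\le0,\qquad\tau\le\beta\le3,\qquad|\pi_L\xi_1|\le R/2 .
$$

3. {\it The new base pair.} There are two cases.

{\it Case I: $|\pi_L\xi_1|\le R_1$.} Put $P_2=P_1$, $L'=L$, $\omega=0$, $T=\tau$ and $R'=R_1$. Note that $\beta\ll1$.

{\it Case II: $|\pi_L\xi_1|>R_1$.} Let $\zeta(\eta)$ be the minimum of $\Phi/\beta$ over the pairs in the zone with $\pi_L\xi=N\eta$. By the choice of $P_1$, $\zeta$ has a slope of length $N/R_1\approx1$ at $\pi_L\xi_1/N$, with $\rho_1=R_1/(2N)$. Choose $\delta_0\ll1$ with $\tau\delta_0\gg\sigma$, and also with $\delta_0\gg|p|$ if $|p|\ll1$. Apply Lemma~\ref{lem:geom}. Let $P_2$ attain $\zeta(\eta_2)$, and put $\omega=-\beta\nu/N$, $T=\beta\delta$ and $R'=rN$.

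In both cases $\sigma\ll T\ll1$. Write $P_2=(x_2,y_2,s_2)$. We have $\Phi(P_2)\le\Phi(P_1)+\beta\le3$, so $\|x_2\|+\|y_2\|\le\frac12$ by \eqref{coercive}. Consider a pair $(x_2+x,y_2+y,s)$, and from now on write $\xi=x-\lambda y$. Suppose that
\begin{equation}\label{near}
\|x\|,\|y\|\le\tfrac12,\qquad|\pi_{L'}\xi|\le R',\qquad\hbox{and, in Case II, }\ |(\pi_L-\pi_{L'})\xi|\le\delta^{2/3}N .
\end{equation}
Then this pair lies in the zone, and
\begin{equation}\label{lower}
\Phi(x_2+x,y_2+y)\ge\Phi(P_2)-\omega\cdot\xi-8T .
\end{equation}

4. {\it The two gradients nearly agree.} Let $\theta_2=\theta'(a(x_2))$. We claim that
\begin{equation}\label{neutral}
|\theta_2p-q|\ll T .
\end{equation}
If $|p|\gtrsim1$, then $\theta$ is the identity and the claim is clear. If $|p|\ll1$ and $\beta\gtrsim1$, we are in Case II and $|p|\approx|q|\ll T$.

Finally let $|p|\ll1$ and $\beta\ll1$. Let $x_*$ attain the floor for the state $s_2$ and the window containing $\pi_Lx_2$. Then $(x_*,y_2,s_2)$ is a pair in the zone, and its projected discrepancy is within $R_1$ of $\pi_L\xi_1$. By the minimality of $P_1$,
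$$
\Phi(x_*,y_2)\ge\Phi(P_1)-2\beta\ge\Phi(P_2)-3\beta .
$$
Therefore $0\le a(x_2)-a(x_*)\lesssim\beta\ll\ell$. So $\theta'=\mu$ within $\ell/2$ of $a(x_2)$, and \eqref{neutral} follows from $\sigma\ll T$.

\medskip
5. {\it The new trap.} Let $H=(T+|p|)^{2/3}$ and
$$
\|x\|'=\frac{\|x\|}{T}+\frac{3|(\pi_L-\pi_{L'})x|}{\delta^{2/3}N}+\frac{|p\cdot x|}{H}.
$$
The second term is omitted in Case I, and the third is omitted if $|p|\gtrsim1$.

Suppose $\|x\|',\|y\|'\le1$ and $|\pi_{L'}\xi|\le R'$. Then \eqref{near} holds, and the increments of $a$ and $b$ differ from $p\cdot x$ and $q\cdot y$ by at most $10T$. In the first and third cases of Step 4, $\theta$ is affine over the increment of $a$. In the second case it is affine up to an error $\lesssim H^2\ll T$. So \eqref{lower} gives, for some $C\approx1$,
$$
p'\cdot x-q'\cdot y\ge-1,\qquad\hbox{where }\ p'=\frac{\theta_2p+\omega}{CT},\quad q'=\frac{q+\lambda\omega}{CT}.
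$$
After translating $P_2$ to the origin, this is (T3) for the type $(V,L')$.

Property (T1) follows from \eqref{neutral} and $\sigma\ll T$, from $|p|/H\le|p|^{1/3}$, and in Case II from $|\omega|/T\lesssim1/(\delta N)\ll1$.

For (T2), first let $c\in V\setminus L$ be short. Then $|\omega\cdot c|\lesssim1/N\ll|p\cdot c|$. So $p'\cdot c$ and $q'\cdot c$ have the same sign and are both of size $\approx|p\cdot c|/T$. This quantity is $\gg\|c\|/T$, $\gg|p\cdot c|/H$ and $\gg1/(NT)$. Since $T\lesssim\delta$ in Case II, it is $\gg\|c\|'+1/N$. Next let $c\in L\setminus L'$ be short. Then $q'\cdot c=\lambda\,p'\cdot c$, and $|p'\cdot c|\approx1/(\delta N)\gg\|c\|'+1/N$.

Thus we have a trap. In Case II, $L'\subsetneq L$. In Case I, $|p'|\approx|p|/\tau\gg1$.
\end{proof}

\begin{lemma}\label{lem:C}
If there is a trap of type $(V,L)$ with $|p|\gg1$, then there is one of type $(V',L)$ with $V'\subsetneq V$.
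\end{lemma}

\begin{proof}
1. Let $V'$ be the span of the short $c\in V$ with $|p\cdot c|\ll|p|$. It contains $L$. By \eqref{short}, $|\pi_{V'}p|\ll|p|$, so $V'\ne V$. Every short $c\in V\setminus V'$ has $|p\cdot c|\gtrsim|p|$. Choose $H$ with $1+|\pi_{V'}p|\ll H\ll|p|$, and define on $V'$
$$
\|x\|'=8\|x\|+\frac{|p\cdot x|+|q\cdot x|}{H}.
$$
Then $\|c\|'\ll1$ for short $c\in V'$.

Partition $L$ into windows of diameter $R/4$. Let $M\lesssim1$ be $\#S$ times the number of windows within $R$ of the projection of some site. Consider the classes of $V\cap\Z^n$ modulo $V'\cap\Z^n$ which lie within $(M+1)\varrho$ of $V'$. By \eqref{short} they have uniformly short representatives $z$, which we call {\it layers}. The zero class is represented by $0$. A layer $z$ is {\it occupied} if there is a pair $(x+z,y+z,s)$ with
$$
x,y\in V',\qquad\|x\|',\|y\|'\le2,\qquad|\pi_L(x-\lambda y)|\le R/4 .
$$

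2. We claim that at most $M$ layers are occupied. Otherwise there are two such pairs, in layers $z_1\ne z_2$, with the same state $s$ and with $\pi_Lx_1,\pi_Lx_2$ in the same window. Label them so that $p\cdot(z_2-z_1)\gtrsim|p|$. The pair $(x_1+z_1,y_2+z_2,s)$ lies in the zone, and
$$
p\cdot(x_1+z_1)-q\cdot(y_2+z_2)\le4H+|(p-q)\cdot z_2|-p\cdot(z_2-z_1)<-1 .
$$
This contradicts (T3) and proves the claim. Hence for some $i\in\{0,\dots,M\}$ no occupied layer has $i\varrho<\dist(z,V')\le(i+1)\varrho$.

\medskip
3. Define a system in $V'$ whose states are the $(s,z)$ with $\dist(z,V')\le i\varrho$. Put $(x,(s,z))$ in $X'$ if $(x+z,s)\in X$. Define $Y'$ in the same way, with the inherited rank. Let $p'=\frac12\pi_{V'}p$, $q'=\frac12\pi_{V'}q$ and $R'=R/8$. Properties (T1) and (T2) hold because $H\gg1+|\pi_{V'}p|$.

A pair in the new zone corresponds to a pair $(x+z,y+z,s)$ in the old zone. Since $|(p-q)\cdot z|\le1$, it satisfies $p'\cdot x-q'\cdot y\ge-1$. The old pair has a successor, with some step $e$. Let $z'$ be the layer of $z+e$, and put $e'=z+e-z'\in V'$. The vectors $e'$ are uniformly short, so $\|e'\|'\ll1$ and the successor occupies $z'$. By the choice of $i$, $\dist(z',V')\le i\varrho$. So the successor belongs to the new system, with step $e'$. This proves (T3).
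\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pairs}]
We assumed the proposition false and obtained a trap. Take a trap with $\dim V+\dim L$ minimal. We know that $V\ne\{0\}$. By Lemma~\ref{lem:A}, $L\ne V$. By Lemma~\ref{lem:B} we may assume that $|p|\gg1$. Lemma~\ref{lem:C} now contradicts minimality.
\end{proof}

\section{From supersolutions to the lattice and back}

We return to ordinary notation. Fix $\delta\in(0,\frac1{10})$ and a finite set $\mathcal A\subset(0,\infty)$ of slopes. Let $C_0$ and $\kappa$ be as in Lemma~\ref{lem:grad}. We will choose a large $\ell\ge2/\delta$ and then a small $h>0$, depending only on $\delta$, $\mathcal A$ and universal constants. Put
$$
A=\ell\max\mathcal A,\qquad\ell'=\ell+3\sqrt n .
$$
A Lipschitz function $w$ with $0\le w\le A$ is {\it admissible} if $F(D^2w,y)\ge0$ in $\{w>0\}$ and, almost everywhere,
$$
|Dw|\le C_0(1+w),\qquad|Dw|\le(1+\delta)g\ \hbox{ in }\{w<\kappa\}.
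$$
This class contains $0$ and $A$, and it is closed under minima and integer translations.

\subsection{The rules}

Divide each unit cell $z+[0,1]^n$ into equal closed cubes $Q$, so small that admissible functions oscillate by at most $h$ on each. Our atoms are the $(Q,k)$ with $k\in h\Z\cap(0,A]$. They form a set $\Z^n\times S$ with $S$ finite. The {\it pattern} of a function $w$, and the {\it dry set} of a set $W$ of atoms, are
$$
\{(Q,k):\ \min_Qw\ge k\}\qquad\hbox{ and }\qquad D(W)=\bigcup\{Q:\ (Q,h)\notin W\}.
$$

Call $W$ {\it consistent} if its restriction to each box $z+[-n,n]^n$, $z\in\Z^n$, is the pattern of an admissible function on that box. This condition is expressed by finitely many rules. Indeed, the admissible patterns on a box are closed under intersection and include the full pattern. So a set $\Sigma$ of atoms in the box is such a pattern exactly when it contains every atom common to all admissible patterns containing $\Sigma$. For each $\Sigma$ and each such common atom, take the rule that $\Sigma$ implies this atom. These are the {\it consistency rules}.

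For $\alpha\in\mathcal A$, the {\it$\alpha$-rules} at $z$ say the following. If $(Q,h)\in W$ for all $Q$ meeting $B_{\ell+2\sqrt n}(z)$, then $(Q,k)\in W$ for all $Q\subset z+[0,1]^n$ and all $k\le\alpha\ell$.

Given an $\e$-supersolution $v$ and $r>0$, define
\begin{equation}\label{erode}
w(y)=\min\Big\{A,\ \frac1\e\min_{e\in\Z^n,\ |e|\le r/\e}v\big(\e(y+e)\big)\Big\}.
\end{equation}
By Lemma~\ref{lem:grad}(b), $w$ is admissible provided that $v$ is reduced within $2\e$ of each point used in \eqref{erode} at which $v\le A\e$.

\begin{lemma}\label{lem:encode}
Let $v_k$ be reduced $\e_k$-supersolutions near $\bar B_r(x_0)$, with $\e_k\to0$ and $v_k\to v$ uniformly. Suppose that $v$ satisfies the hypothesis of Lemma~\ref{lem:slope}(a), let $\rho$ be given by that lemma, and suppose $\alpha=(1-\delta)\beta\in\mathcal A$. Then for large $k$ the pattern of the function \eqref{erode} built from $v_k$ obeys the $\alpha$-rules at all $z$ with $|\e_kz-x_0|\le\rho$.
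\end{lemma}

\begin{proof}
Suppose that $w>0$ in $B_{\ell+2\sqrt n}(z)$. Every point of $\bar B_{r/\e_k}$ is within $\sqrt n$ of a lattice point of that ball. Hence $v_k>0$ in the ball $B'$ of radius $r+\e_k(\ell+\sqrt n)$ about $\e_kz$. For $y\in z+[0,1]^n$, the points used in \eqref{erode} lie in $B'$, at distance at least $\e_k\ell$ from $\partial B'$. Lemma~\ref{lem:slope}(a) gives $w(y)\ge\alpha\ell$.
\end{proof}

\subsection{Construction of barriers}

\begin{lemma}\label{lem:decode}
There is a universal $C_1$ such that the following holds for large $\ell$ and then small $h$. Let $W$ be consistent, with dry set $D\ne\emptyset$, and let $Z\subset\Z^n$ be finite. Let $\psi\ge0$ be continuous in an open set $U$. Assume:
\begin{itemize}
\item[(i)] $F(D^2\psi,y)\ge0$ where $\dist(\cdot,D+Z)>2\sqrt n$.
\item[(ii)] Whenever $\dist(y,D)=\ell'$, $e\in Z$ and $y+e\in U$, there is $\alpha\in\mathcal A$ such that $W$ obeys the $\alpha$-rules at the site of a cell containing $y$, and $\psi(y+e)\le(1-4\delta)\alpha\ell'$.
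\end{itemize}
Then there is a $1$-supersolution $v\le\psi+C_1$ in $U$, with equality where $\dist(\cdot,D+Z)\ge\ell'$.
\end{lemma}

\begin{proof}
1. Let $w_z$ be an admissible function realizing $W$ on $z+[-n,n]^n$. Two of these functions differ by at most $2h$ on a common cube. Put
$$
w_0(y)=\min_{|y-z|\le n}\big\{w_z(y)+h|y-z|^2\big\}.
$$
Since $n^2-n/4>2$, the minimum is never attained with $|y-z|=n$. So $w_0$ is Lipschitz and is within $Ch$ of each $w_z$. It satisfies $|Dw_0|\le C(1+w_0)$ and
$$
F(D^2w_0,y)\ge-Ch\ \hbox{ in }\{w_0>Ch\},\qquad|Dw_0|\le(1+\delta)g+Ch\ \hbox{ in }\{w_0<\kappa\},
$$
with $C$ universal. On $D$ we have $w_0\le Ch$. Hence, for small $h$, $w_0\le\kappa/4$ within $c\kappa$ of $D$, and $w_0$ is universally bounded within $2\sqrt n$ of $D$.

\medskip
2. Choose a smooth, increasing, bounded and Lipschitz function $f\ge0$ on $[0,\infty)$ with $\PP^+(D^2f(|y|))\le-1$ for $c\kappa/2\le|y|\le\ell'+1$. It does not depend on $h$. Let
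$$
w=(1-2\delta)\big(w_0+Ch\,f(\dist(\cdot,D))-\kappa/2\big)_+ .
$$
Let $h$ be small. Where $w>0$ we have $w_0>\kappa/4$, hence $\dist(\cdot,D)>c\kappa$. The added term is a minimum of smooth radial functions, so it corrects the error $-Ch$ at such points as long as $\dist(\cdot,D)<\ell'$. Near a zero of $w$ we have $w_0<\kappa$, and so $|Dw|\le(1-\delta/2)g$. Thus $w$ is a $1$-supersolution in $\{\dist(\cdot,D)<\ell'\}$. Also $w<C_1$ within $2\sqrt n$ of $D$, for a universal $C_1$.

For $y$, $e$ and $\alpha$ as in (ii), the premise of the $\alpha$-rules holds. Therefore, if $\ell$ is large,
\begin{equation}\label{edge}
w(y)\ge(1-2\delta)(\alpha\ell-1)>\psi(y+e)+C_1 .
\end{equation}

3. Let $v(x)$ be the minimum of $\psi(x)+C_1$ and of the numbers $w(x-e)$ with $e\in Z$ and $\dist(x-e,D)<\ell'$. By \eqref{edge}, no translate of $w$ attains the minimum near the edge of its domain. The function $\psi+C_1$ attains it only where $\dist(\cdot,D+Z)>2\sqrt n$, and there it is a positive supersolution by (i). So $v$ is continuous and is a $1$-supersolution.
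\end{proof}

\section{In general domains}

\begin{theorem}\label{thm:comp}
If $\Theta'\prec\Theta$, then $\displaystyle\limsup_{\e\to0}u^\e_{\Theta'}\le\liminf_{\e\to0}u^\e_\Theta$ in $\R^n$.
\end{theorem}

\begin{proof}
Let $u^\e=u^\e_\Theta$ converge uniformly to $u$ along a sequence $\mathcal E$ tending to $0$. By equicontinuity it suffices to show that $u^{\e'}_{\Theta'}\le u+o(1)$ as $\e'\to0$ through all values. Put
$$
d(x)=\dist(x,\{u=0\}),\qquad\hat u(x)=\min_{\bar B_{2r}(x)}u .
$$
Fix $r$ and $\delta$ so small that $d>5r$ on $K\cup\overline{\Omega'}$ and $(1-6\delta)\min_K\hat u\ge t'$. The function $\hat u$ vanishes on $\{d\le2r\}$. As a minimum of translates of $u$, it satisfies $\bar F(D^2\hat u)\ge0$ in $\{d>2r\}$.

\medskip
1. {\it Matching slopes.} Let $d(x)=r$ and $B=B_r(x)$. We claim that there is one $\beta>0$ for which $u$ satisfies the hypothesis of Lemma~\ref{lem:slope}(a) and $\hat u$ satisfies that of Lemma~\ref{lem:slope}(b).

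If $d<2r$ on $\bar B$, then $\hat u$ vanishes near $\bar B$, and Hopf's lemma for $u$ provides $\beta$. Otherwise $d(x')=2r$ for some $x'\in\bar B$. Then every zero $y\in\partial B$ of $u$ is antipodal to $x'$, so $y$ and $x'$ are unique. Take $\beta$ from Lemma~\ref{lem:linear} at $y$. The hypothesis on $u$ holds, and $\hat u$ vanishes near each point of $\partial B$ other than $x'$. If $\xi\cdot\nu_{x'}\ge0$, then
$$
\hat u(x'+\xi)\le u(y+\xi)=\beta\,\xi\cdot\nu_{x'}+o(|\xi|).
$$
If $\xi\cdot\nu_{x'}<0$, then $\hat u(x'+\xi)=O(|\xi|^2)$, because $\hat u$ is Lipschitz near $x'$ and vanishes in $B_{2r}(y)$. This proves the claim.

Apply Lemma~\ref{lem:slope} at each such $x$, with $U=B_{2r}(x)$. By compactness we find finitely many $x_i$, $\beta_i$ and $\rho_i\le r/4$, and a number $0<\eta\le\min_i\rho_i/4$, such that the balls $B_{\rho_i/4}(x_i)$ cover $\{|d-r|\le3\eta\}$.

\medskip
2. {\it The rules at scale $\e$.} Let $\alpha_i=(1-\delta)\beta_i$ and $\mathcal A=\{\alpha_i\}$. Fix $\ell$ and $h$ as in Lemma~\ref{lem:decode}. We use the following rules and regions:
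\begin{itemize}
\item the consistency rules, in a ball containing the $3$-neighborhood of the supports of all $u^\e$;
\item the $\alpha_i$-rules, in $B_{\rho_i/2}(x_i)$;
\item the rules with $\Sigma=\emptyset$, one for each state, in $\{d\ge r+2\eta\}$.
\end{itemize}
None of these depends on $\e$ or $\e'$.

Let $W^\e$ be the pattern of the function \eqref{erode} built from $u^\e$. For small $\e\in\mathcal E$ this function is admissible in $\R^n$. It equals $A$ on the cells with $d(\e z)\ge r+\eta$, and Lemma~\ref{lem:encode} applies at each $x_i$. So $W^\e$ obeys every rule within $\eta$ of its region, which means that
$$
W_\e(\eta)\subset W^\e .
$$
By Lemma~\ref{lem:least}(b), if $d(\e z)\le r-o(1)$, then $u^\e$ has a zero within $r-\sqrt n\,\e$ of $\e z$. In that case the cell at $z$ contains a cube $Q$ with $(Q,h)\notin W^\e$.

\medskip
3. {\it Change of scale.} Given a small $\e'$, choose $\e\in\mathcal E$ with $\e\le\e'$. Let $W=W_{\e'}(0)$ and $D=D(W)$. By Theorem~\ref{thm:lattice},
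$$
(y,s)\in W\ \hbox{ and }\ |\e x-\e'y|\le\sqrt n\,\e\quad\Longrightarrow\quad(x,s)\in W^\e .
$$
So $W$ stays well inside the region of the consistency rules. Since the empty pattern is admissible, $W$ is consistent everywhere. Moreover,
\begin{equation}\label{dry}
\hbox{every point with }d\le r-o(1)\hbox{ is within }\sqrt n\,\e'\hbox{ of }\e'D,\qquad\e'D\subset\{d<r+3\eta\}.
\end{equation}
The last inclusion comes from the rules with $\Sigma=\emptyset$.

\medskip
4. {\it The outer barrier.} Let $D^*=\e'D+\bar B_r$. By \eqref{dry},
$$
\{d\le2r-o(1)\}\subset D^*\subset\{d\le3r\}.
$$
Let $\phi$ equal $0$ on $D^*$ and $\min_K\hat u$ on $K$, and solve $F(D^2\phi,\frac x{\e'})=0$ elsewhere. The domain has exterior tangent balls of a fixed radius, so these functions exist and are equicontinuous. Each is a subsolution off $K$ and a supersolution off $D^*$. By Theorem~\ref{thm:evans} and comparison in $\{d>2r\}\setminus K$,
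$$
\phi\le\hat u+o(1)\quad\hbox{ uniformly}.
$$

5. {\it Patching.} We apply Lemma~\ref{lem:decode} in $\R^n$, with
$$
Z=\Z^n\cap\bar B_{r/\e'},\qquad\psi(y)=(1-6\delta)\,\phi(\e'y)/\e' .
$$
Every point of $D^*/\e'$ is within $\sqrt n$ of $D+Z$, so (i) holds.

For (ii), let $\dist(y,D)=\ell'$, and let $y_*\in D$ be nearest to $y$. By \eqref{dry}, $|d(\e'y_*)-r|\le3\eta$. So $\e'y_*\in B_{\rho_i/4}(x_i)$ for some $i$, and $W$ obeys the $\alpha_i$-rules at the site of $y$. The function $\phi$ vanishes on $B'=B_r(\e'y_*)$, and for $e\in Z$ the point $\e'(y+e)$ is within $\e'\ell'$ of $B'$. Lemma~\ref{lem:slope}(b) gives
$$
\psi(y+e)\le(1-6\delta)(1+\delta)\beta_i\ell'\le(1-4\delta)\alpha_i\ell' .
$$

Rescaling the function from Lemma~\ref{lem:decode}, we obtain an $\e'$-supersolution in $\R^n$. It is at most $(1-6\delta)\phi+C_1\e'$, with equality on $K\cup\Omega'$. So it is at least $t'$ on $K'$ and is positive in $\Omega'$. Therefore
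$$
u^{\e'}_{\Theta'}\le\phi+C_1\e'\le u+o(1),
$$
as required.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{main} (a) and (b).}
Let $\underline u_\Theta$ and $\bar u_\Theta$ be the lower and upper limits of $u^\e_\Theta$. By Lemma~\ref{lem:least} they are continuous and compactly supported, and $u^\e_\Theta$ homogenizes if they coincide.

For an increasing family $\Theta_s$, Theorem~\ref{thm:comp} shows that the open intervals $(\int\underline u_{\Theta_s},\int\bar u_{\Theta_s})$ are pairwise disjoint. So all but countably many of them are empty.

Next let $\beta\Theta=(\beta t,\beta K,\beta\Omega)$. By (F1), $u^{\beta\e}_{\beta\Theta}(x)=\beta u^\e_\Theta(x/\beta)$. If $\beta\Theta\prec\Theta$, Theorem~\ref{thm:comp} gives $\beta\bar u_\Theta(x/\beta)\le\underline u_\Theta(x)$. Letting $\beta\to1$ completes the proof of (b).

By Lemma~\ref{lem:least}(c), Theorem~\ref{thm:comp} also applies to $u^\e_{t',K'}$ and $u^\e_{t,K}$ whenever $t'<t$ and $K'\subset K$. The same two arguments prove (a) for general $K$, and for $K$ star-shaped about the origin.

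If $K$ is star-shaped about $x_0$, let $K'=x_0+\beta(K-x_0)\subset K$ and $t'=\beta t$. Moving $K'$ by $O(\e)$ turns it into an $\e\Z^n$-translate of $\beta K$. By equicontinuity, $u^\e_{t',K'}\ge\beta t-o(1)$ on that translate. Since a multiple of a supersolution by a constant larger than $1$ need not be a supersolution, we use instead a height $t''\in(\beta t,t)$. For small $\e$ we have $u^\e_{t'',K'}\ge\beta t$ on the translate, so $u^\e_{t'',K'}$ lies above the corresponding translate of $u^\e_{\beta t,\beta K}$. Theorem~\ref{thm:comp} for $(t'',K')$ and $(t,K)$ then gives $\beta\bar u(x_0+(x-x_0)/\beta)\le\underline u(x)$, and we let $\beta\to1$. \hfill$\Box$

\section{The homogenized boundary condition}

\begin{theorem}\label{thm:limit}
Let $u$ be a uniform limit of $u^\e_\Theta$ along a sequence $\e\to0$. Let $x_0\in\partial\{u>0\}$, and let $\varphi$ be smooth with $\varphi(x_0)=0$ and $D\varphi(x_0)=-\beta_0\nu$, where $\beta_0>0$ and $|\nu|=1$.
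\begin{itemize}
\item[(a)] If $\varphi\le u$ near $x_0$, then $\beta_0\le\bar\mu(\nu)$.
\item[(b)] If $\varphi_+\ge u$ near $x_0$, $x_0\notin\overline\Omega$, and $\nu$ is totally irrational, then $\beta_0\ge\bar\mu(\nu)$.
\end{itemize}
\end{theorem}

Together with Lemma~\ref{lem:least}, this is Theorem~\ref{main}(c). In this section $\mathcal A=\{\alpha\}$. We call $W$ {\it closed} if it obeys the consistency rules and the $\alpha$-rules at all sites. Intersections and integer translates of closed sets are closed. Since $A=\alpha\ell$, a closed set which misses an atom has a nonempty dry set.

\begin{lemma}\label{lem:half}
Let reduced $\e_k$-supersolutions $v_k$ converge uniformly to $v$ near $0$, where $\e_k\to0$. Suppose $v(0)=0$, and that a smooth function with gradient $-\beta\nu\ne0$ touches $v$ from below at $0$. Let $\alpha=(1-\delta)\beta$. Then some closed set contains all atoms with $z\cdot\nu<0$ and misses an atom.
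\end{lemma}

\begin{proof}
For small $r$ we have $v>0$ on $\bar B_{2r}(-2r\nu)\setminus\{0\}$. Let $W_k$ be the pattern of the function \eqref{erode} built from $v_k$. By Lemma~\ref{lem:encode}, it obeys all the rules at the sites with $\e_kz$ near $x_1=-r\nu$. Call a site defective if $W_k$ misses one of its atoms.

By Harnack's inequality $v_k$ has zeros tending to $0$. So there are defective sites with $\e_kz\to x_1$. Defective sites cannot accumulate at any other point $x$ of $\bar B_r(-2r\nu)$, because $v>0$ on $\bar B_r(x)$. Let $z_k$ be the defective site nearest to $-2r\nu/\e_k$. Then $\e_kz_k\to x_1$, and any subsequential limit of $W_k-z_k$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
1. For (a), take the set given by Lemma~\ref{lem:half} at $x_0$, with $\beta=\beta_0$. Intersect its translates by all $z\in\Z^n$ with $z\cdot\nu\ge0$. Let $D$ be the dry set of the result, and let $b=\inf_Dy\cdot\nu$, which is finite. Every point with $y\cdot\nu\ge b$ is within $2\sqrt n$ of $D$. So Lemma~\ref{lem:decode} applies with $Z=\{0\}$ and $\psi=(1-4\delta)\alpha(b-y\cdot\nu)_+$. It gives a $1$-supersolution at bounded distance from $\psi$. Thus $\bar\mu(\nu)\ge(1-4\delta)(1-\delta)\beta_0$, and we let $\delta\to0$.

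\medskip
2. For (b), suppose that $\beta_0<\bar\mu(\nu)$. Take a $1$-supersolution $v$ at bounded distance from $\beta(-y\cdot\nu)_+$, with $\beta>\beta_0$. Replace $\e v(\cdot/\e)$, in its positivity set within $B_1$, by the solution with the same boundary values. By comparison with linear functions, these reduced supersolutions still converge to $\beta(-x\cdot\nu)_+$. Choose $\delta$ so small that $\alpha=(1-\delta)\beta$ satisfies $(1+3\delta)\beta_0\le(1-4\delta)\alpha$. Let $W$ be given by Lemma~\ref{lem:half}.

\medskip
3. We construct a closed set whose dry set lies in a cone. For $s\in S$ let
$$
b_s=\inf\{z\cdot\nu:\ (z,s)\notin W\}\in[0,\infty].
$$
Suppose $b_s<\infty$, and consider a minimizing sequence. Since $W$ is closed, each rule $(\Sigma,s)$ has an element $(e,s')\in\Sigma$ with $b_{s'}\le b_s+e\cdot\nu$. Choose one for each rule, and regard it as an edge from $s$ to $s'$ with displacement $e$.

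Every cycle in this finite graph has a displacement $c$ with $c\cdot\nu\ge0$. As $\nu$ is totally irrational, there is $\vartheta_0>0$ such that $c\cdot\nu\ge\vartheta_0|c|$ for the finitely many simple cycles. Every path splits into simple cycles and fewer than $\#S$ further edges. So its displacement satisfies $z\cdot\nu\ge\vartheta_0|z|-C$.

Fix $s_0$ with $b_{s_0}<\infty$. The atoms which cannot be reached from $(0,s_0)$ along these edges form a closed set. Its dry set $D$ is nonempty, and $y\cdot\nu$ attains its minimum on $D$ at some $y_0$. For some $\vartheta>0$,
\begin{equation}\label{cone}
(y-y_0)\cdot\nu\ge\max\{0,\ \vartheta_0|y-y_0|-C\}\ge\vartheta|y-y_0|-1\quad\hbox{ for }y\in D .
\end{equation}

4. Let $\phi=(1+\delta)\varphi-C\varphi^2+|x-x_0|^2-\rho^2/2$. Take $C$ large and then $\rho$ small. Then $B_{2\rho}(x_0)$ misses $\Omega$, and in this ball
$$
\PP^+(D^2\phi)<0,\qquad|D\phi+(1+\delta)\beta_0\nu|\le\min(\vartheta,\delta)\beta_0 .
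$$
Also $\phi\ge u+\rho^2/2$ on $\partial B_\rho(x_0)\cap\overline{\{u>0\}}$.

Let $Z$ consist of the $e\in\Z^n$ for which $\e(y_0+e)$ lies in $B_{2\rho}(x_0)\cap\{\phi\le0\}$. Put $\psi(y)=\phi(\e y)_+/\e$ in $U=\e^{-1}B_{3\rho/2}(x_0)$. Every zero of $\psi$ is within $2\sqrt n$ of $y_0+Z$, so (i) of Lemma~\ref{lem:decode} holds. Suppose $\dist(y,D)\le\ell'$, $e\in Z$ and $y+e\in U$. Integrating $D\phi$ from $\e(y_0+e)$ to $\e(y+e)$ and using \eqref{cone}, we find
$$
\psi(y+e)\le2\beta_0+(1+2\delta)\beta_0\ell'\le(1-4\delta)\alpha\ell' .
$$
So Lemma~\ref{lem:decode} yields an $\e$-supersolution $v^\e=\phi_++O(\e)$ in $B_{3\rho/2}(x_0)$.

By Lemma~\ref{lem:least}(b), $v^\e\ge u^\e_\Theta$ near $\partial B_\rho(x_0)$ for small $\e$. Minimality gives $u^\e_\Theta\le v^\e$ in $B_\rho(x_0)$, and hence $u\le\phi_+$ there. But $\phi_+$ vanishes near $x_0\in\partial\{u>0\}$, a contradiction.
\end{proof}

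\end{document}
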